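# Arithmeticity of matrix groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$, no algorithm decides whether finitely many given matrices generate a subgroup of finite index in $\mathrm{SL}_n(\mathbb Z)$. This remains true if the subgroup is promised to be either all of $\mathrm{SL}_n(\mathbb Z)$ or thin and profinitely dense. The same holds for arithmetic subgroups of every almost $\mathbb Q$-simple group of $\mathbb Q$-rank at least 3. We also treat real rank one. For $n\ge12$, the lattice $\mathrm{SO}(n,1;\mathbb Z)$ has a finitely generated free subgroup with undecidable membership problem, and no algorithm distinguishes its generating tuples from bases of thin free subgroups. As a consequence, discreteness is undecidable for groups of hyperbolic isometries with rational entries.

## 1. Introduction

Let $\mathbf G\le \mathrm{GL}_n$ be an algebraic group over $\mathbb Q$. A subgroup of $\mathbf G(\mathbb Q)$ is *arithmetic* if it is commensurable with $\mathbf G(\mathbb Z)$. A Zariski dense subgroup of infinite index in an arithmetic group is *thin*.

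### Previous results

Detinko, Flannery and O'Brien [DFO] gave an algorithm that decides whether a finitely generated subgroup has finite index in a finitely generated solvable-by-finite linear group over a number field. Arithmeticity is also decidable when $\mathbf G$ is solvable [DFG].

The central case is that of simple $\mathbf G$, where the task is to tell arithmetic groups from thin ones [Sa]. This is problem (AT) of Detinko and Flannery [DF1]. They record that it is open even for subgroups of $\mathrm{SL}_n(\mathbb Z)$ [DF2]. The Zariski closure of a finitely generated matrix group is computable [DJK]. So is the smallest arithmetic subgroup containing a finitely generated Zariski dense subgroup of $\mathrm{SL}_n(\mathbb Z)$, $n\geq3$; see [DFH, DF1].

The closest negative results are these.

* Mihailova [Mi] found a finitely generated subgroup with undecidable membership in a product $F\times F$ of free groups. Miller [M1] showed that generation of $F\times F$ is undecidable. Their construction uses normal subgroups of infinite index. It applies to the reducible lattice $\mathrm{SL}_2(\mathbb Z)^2$, but every subgroup it produces has infinite index in $\mathrm{SL}_4(\mathbb Z)$.
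* Dong and Rauzy [DR] showed that torsion-freeness is undecidable in $\mathrm{SL}_4(\mathbb Z)$.
* Kazachkov [Kz] found a free subgroup with undecidable membership in the right-angled Artin group of the pentagon. Yang and Zhang [YZ] deduced that one cannot distinguish free groups from groups containing $\mathbb Z^2$, for tuples in $\mathrm{SL}_{12}(\mathbb Z)$ or for pairs in a larger dimension. In their construction both outcomes have infinite index.
* Kapovich [Ka] showed that discreteness in $\mathrm{SL}_2(\mathbb C)$ is undecidable in the Blum–Shub–Smale model, where inputs are arbitrary real numbers. This does not address rational inputs and Turing machines.

### New results

Let $G$ be a group of rational matrices. A *test sequence* in $G$ is a computable sequence of tuples of fixed length, generating subgroups $H_1,H_2,\ldots$ of $G$, such that $\{j:H_j=G\}$ is not recursive.

**Theorem A.** *Let $\mathbf G$ be a connected almost $\mathbb Q$-simple group of $\mathbb Q$-rank at least 3. Let $G\le\mathbf G(\mathbb Q)$ be finitely generated and contain an arithmetic subgroup. Then $G$ has a test sequence in which every $H_j\ne G$ has infinite index, is discrete in $\mathbf G(\mathbb R)$, is Zariski dense, and maps onto every finite quotient of $G$.*

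This covers $\mathrm{SL}_n(\mathbb Z)$ for $n\ge4$, $\mathrm{Sp}_{2g}(\mathbb Z)$ for $g\ge3$, their analogues over rings of integers, and their subgroups of finite index.

**Theorem B.** *Let $q$ be a rational quadratic form of signature $(n,1)$, $n\ge12$. Every arithmetic subgroup of $\mathrm{SO}(q)$ has a finitely generated free subgroup with undecidable membership problem.*

I know of no earlier example of a real hyperbolic lattice with undecidable membership problem.

**Theorem C.** *Let $\mathbf G$ be $\mathrm{SO}(q)$ as in Theorem B, or $\mathrm{SL}_n$ with $n\ge11$. Let $G\le\mathbf G(\mathbb Q)$ be finitely generated and contain an arithmetic subgroup. Then $G$ has a test sequence in which every $H_j\neq G$ is freely generated by the given tuple, has infinite index, and is discrete and Zariski dense.*

**Corollary D.**

1. *For an arithmetic group $G$ as in Theorem A or C, it is undecidable whether a finite subset generates $G$, and whether it generates an arithmetic group. No algorithm halts exactly on the finite subsets that generate thin groups.*
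2. *Let $L$ be $\mathrm{SL}_n(\mathbb R)$ with $n\ge4$, or $\mathrm{SO}(n,1)^\circ$ with $n\ge12$. No algorithm decides whether finitely many rational matrices in $L$ generate a discrete group, even if the group is promised to be either discrete or dense.*

*Proof.* The first sentence of (1) is immediate. Arithmetic groups are finitely presented, so coset enumeration halts exactly on subgroups of finite index. Running it alongside an algorithm that halts on thin groups would decide the test sequence.

For (2), choose $G$ dense in $L$. In the first case take $\mathrm{SL}_n(\mathbb Z[1/2])$. In the second, adjoin a rational rotation of infinite order to $L\cap\mathrm{SO}(n,1;\mathbb Z)$. The Lie algebra of the closure is nonzero, and it is an ideal by Borel density. Hence the closure is $L$. ∎

The cases $\mathrm{SL}_3(\mathbb Z)$, $\mathrm{Sp}_4(\mathbb Z)$ and $\mathrm{SO}(n,1;\mathbb Z)$ for $4\le n\le11$ are not settled here.

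### Method and credit

We split a generating set of $G$ into two parts, conjugate one part by a test element $p$, and add a subgroup $M$. If $p\in M$, the conjugation can be undone and we obtain $G$. If $p\notin M$, the two parts are always separated by a nontrivial element, and ping-pong yields a free product.

Conjugation by a test element also appears in [YZ, Lemma 3.3], inside an ambient free product. Here the two parts together generate the whole lattice. The ping-pong is of the kind introduced by Tits [Ti]. Sections 2 and 3 give the complete, elementary proof for $\mathrm{SL}_n$, and Section 4 treats the other groups in Theorem A.

The proof of Theorem B follows Kazachkov's route from arithmetic progressions through double cosets to membership [Kz]. His commuting subgroups are unavailable in rank one. We replace them by fibrations of a hyperbolic 3-manifold, in the spirit of Sun's non-separable subgroups [Su], and by a doubling construction in the spirit of [BC].

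## 2. Reducing membership to generation

In this section $\mathbf G$ is connected, and $G\le\mathbf G(\mathbb Q)$ is finitely generated and Zariski dense. The groups in Theorems A and C are Zariski dense by Borel's density theorem. We write $v\otimes f$ for the map $x\mapsto f(x)v$, and $\|g\|_V$ for the operator norm of $g$ on a real representation $V$.

**Definition.** A subgroup $\Gamma\ne1$ of $G$ is *well placed* if there are a real algebraic representation $V$ of $\mathbf G$, an element $t\in G$, an integer $d\ge1$, nonzero $v\in V$ and $f\in V^*$, and $c>0$, such that on $V$
$$(t-1)^d=v\otimes f,\qquad (t-1)^{d+1}=0,$$
and
$$|f(\gamma v)|\ge c\|\gamma\|_V\qquad\text{for all }\gamma\in\Gamma\setminus\{1\}.\tag{1}$$

Note that $f(v)=0$, because $(t-1)^{2d}=0$.

Given $X\subset G$ and $\tau\in G$, an *alternating word* is a nonempty product whose factors are alternately elements of $X$ and powers $\tau^m$ with $m\ne0$. It may begin and end with either kind of factor.

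**Lemma 2.1.** *Let $t,v,f$ be as above, and suppose that $|f(xv)|\ge c\|x\|_V$ for all $x\in X$. For some power $\tau$ of $t$, all alternating words lie outside a fixed neighbourhood of $1$ in $\mathbf G(\mathbb R)$.*

*Proof.* If $y$ is close enough to $v$, then for all $x\in X$
$$|f(xy)|\ge \tfrac c2\|x\|_V\ge c'\|xy\|,$$
with $c'>0$ fixed. So every $x\in X$ maps a fixed neighbourhood $O$ of $[v]$ in $\mathbb P(V)$ into the compact set
$$B=\{[y]:|f(y)|\ge c'\|y\|\}.$$
Since $[v]\notin B$, we can choose $z\in O\setminus B$ outside $\mathbb P(\ker f)$. Choose a closed neighbourhood $A\subset O$ of $[v]$ with $z\notin A$.

As $|m|\to\infty$ we have $t^m/\binom md\to v\otimes f$. Hence there is $N$ with $t^m(B\cup\{z\})\subset A$ whenever $|m|\ge N$. Put $\tau=t^N$. Since $x(A\cup\{z\})\subset B$ for $x\in X$, every alternating word maps $z$ into $A\cup B$. This set is closed and does not contain $z$. ∎

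**Proposition 2.2.** *Let $\Gamma\le G$ be well placed. There are generators $\tau,y_1,\dots,y_k$ of $G$ with the following property. For $M\le\Gamma$ and $p\in\Gamma$, put*
$$H(M,p)=\langle M,\ \tau,\ py_1p^{-1},\dots,py_kp^{-1}\rangle .$$

*(a) If $p\in M$, then $H(M,p)=G$.*

*(b) If $p\notin M$, then $H(M,p)$ is the free product of $M$ and a free group with basis $\tau,py_1p^{-1},\dots,py_kp^{-1}$. It is discrete, and $H(M,p)\cap\Gamma=M$.*

*Proof.* The Zariski open set
$$\mathcal O=\{g:f(gv)f(g^{-1}v)\ne0\}$$
is nonempty by (1). Let $g_1,\dots,g_{k-1}$ generate $G$. Since $\mathbf G$ is irreducible and $G$ is Zariski dense, there is $g\in G$ with $g,gg_1,\dots,gg_{k-1}\in\mathcal O$. Call these elements $s_1,\dots,s_k$. They generate $G$.

After decreasing $c$, Lemma 2.1 applies to
$$X=(\Gamma\setminus\{1\})\cup\{s_1^{\pm1},\dots,s_k^{\pm1}\}.$$
Take the resulting $\tau$ and put $y_i=\tau^is_i\tau^i$. Then $\tau,y_1,\dots,y_k$ generate $G$, which proves (a).

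Call an alternating word a *block* if it begins and ends with a power of $\tau$. Nonzero powers of $\tau$ are blocks. So are nonempty reduced words in the $y_i$: at the junction of $y_i^{\epsilon}y_j^{\delta}$, with $\epsilon,\delta=\pm1$, the exponent of $\tau$ is $\epsilon i+\delta j\ne0$.

Suppose $p\notin M$. Take a reduced word in the abstract free product $M*\mathbb Z*F_k$ that does not lie in $M$. Its image in $H(M,p)$ has the form
$$\gamma_0w_1\gamma_1\cdots w_l\gamma_l,\qquad l\ge1,$$
where the $w_i$ are blocks and $\gamma_i\in\Gamma$. For $0<i<l$, the element $\gamma_i$ has one of the forms
$$\mu\ \text{ or }\ p^{-1}\mu p\quad(\mu\in M\setminus\{1\}),\qquad \mu p\ \text{ or }\ p^{-1}\mu\quad(\mu\in M).$$
None of these is trivial. So the image is an alternating word, after omitting $\gamma_0$ or $\gamma_l$ if trivial.

The image remains an alternating word after multiplication by any element of $\Gamma$. By Lemma 2.1 it therefore does not lie in $\Gamma$. This proves the free product decomposition and $H(M,p)\cap\Gamma=M$. Every nontrivial element of $H(M,p)$ is an alternating word, so the group is discrete. ∎

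**Corollary 2.3.** *Let $M\le\Gamma\le G$ be finitely generated, with $\Gamma$ well placed and membership in $M$ undecidable in $\Gamma$. Let $p_1,p_2,\dots$ list the words in the generators of $\Gamma$. Then the groups $H_j=H(M,p_j)$ form a test sequence, and every $H_j\ne G$ is discrete and has infinite index.*

*Proof.* Membership in a subgroup of finite index is decidable, so $[\Gamma:M]=\infty$. Apply Proposition 2.2. The generators of $H_j$ are computed from $p_j$ and finitely many fixed matrices. ∎

**Corollary 2.4.** *Suppose that for every $r\geq2$ the group $G$ has a well-placed subgroup isomorphic to $F_r\times F_r$. Then the conclusion of Theorem A holds for $G$.*

*Proof.* Miller [M2] constructed a nontrivial finitely presented group $Q=F/N$, with $F=F_r$, all of whose nontrivial quotients have unsolvable word problem. In particular $Q$ has no nontrivial finite quotient. Mihailova's subgroup
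$$M=\{(g,h)\in F\times F:gN=hN\}$$
is generated by the pairs $(x,x)$, for $x$ a generator of $F$, and $(\rho,1)$, for $\rho$ a relator of $Q$. We have $(w,1)\in M$ exactly when $w=1$ in $Q$. So Corollary 2.3 applies with $\Gamma=F\times F$.

Let $\pi$ be a homomorphism from $G$ to a finite group. The group $\pi(F\times1)/\pi(N\times1)$ is a finite quotient of $Q$, hence trivial. The same holds for the other factor. Since $N\times N\le M$, we get $\pi(M)=\pi(\Gamma)$. Thus $\pi(p_j)\in\pi(H_j)$, and so $\pi(H_j)=\pi(G)$.

Finally, suppose an integer polynomial vanishes on $H_j$ but not on $G$. Then these groups have different images modulo a large prime, which we have just excluded. So $H_j$ is Zariski dense. ∎

## 3. Theorem A for $\mathrm{SL}_n$

For a $2\times2$ matrix $g$, let $\|g\|$ be the largest absolute value of an entry. Fix an integer $K\ge4$ and put
$$\varepsilon=\frac1{K-1},\qquad u=\begin{pmatrix}1&K\\0&1\end{pmatrix},\qquad l=\begin{pmatrix}1&0\\K&1\end{pmatrix}.$$

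**Lemma 3.1.** *The elements $u^ilu^{-i}$, $1\le i\le r$, freely generate a group $F$. Every $g\in F\setminus\{1\}$ satisfies*
$$\|g\|=|g_{12}|\ge1/\varepsilon,\qquad |g_{11}|,\,|g_{21}|,\,|g_{22}|\le\varepsilon|g_{12}|.$$

*Proof.* A nonempty reduced word $g$ in these elements is an alternating product of nonzero powers of $u$ and $l$ that begins and ends with a power of $u$. As Möbius maps, nonzero powers of $u$ send $[-1,1]$ into $\{x\in\mathbb R:|x|\ge K-1\}$. Nonzero powers of $l$ send this set back into $[-1,1]$.

Hence $g(0)=g_{12}/g_{22}$ and $g^{-1}(0)=-g_{12}/g_{11}$ are finite and have absolute value at least $1/\varepsilon$. This gives $g\neq1$ and the bounds on $g_{11}$, $g_{22}$ and $g_{12}$. Finally,
$$|g_{21}|=|g_{11}g_{22}-1|/|g_{12}|\le2\varepsilon^2|g_{12}|\le\varepsilon|g_{12}|.\qquad∎$$

Let $(g,h)\in F\times F$ act on $\mathbb Z^4=\mathbb Z^2\otimes\mathbb Z^2$ as $g\otimes h$. Put $v_0=e_2\otimes e_2$, and let $f_0$ be the sum of the other three coordinates. Then $t=1+v_0\otimes f_0$ is a transvection. The function $\varphi(\gamma)=f_0(\gamma v_0)$ on $\mathrm{SL}_4$ satisfies
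$$\varphi(g\otimes h)=g_{12}h_{12}+g_{12}h_{22}+g_{22}h_{12}.$$
This equals $g_{12}$ if $h=1$, and $h_{12}$ if $g=1$. If $g,h\ne1$, each of the last two terms is at most a third of the first in absolute value. Therefore
$$|\varphi(g\otimes h)|\ge\tfrac13\|g\|\|h\|\qquad\text{for }(g,h)\ne(1,1).\tag{2}$$
In particular the action is faithful.

Extend these matrices by the identity to $\mathbb Z^n$. By (2), $F\times F$ is well placed in $\mathrm{SL}_n(\mathbb Z)$ for every $n\ge4$. If $G$ contains only a subgroup of finite index in $\mathrm{SL}_n(\mathbb Z)$, take $K$ sufficiently divisible and replace $t$ by a power. Corollary 2.4 now proves Theorem A for $\mathbf G=\mathrm{SL}_n$. ∎

## 4. Theorem A in general

### 4.1 An estimate in $\mathrm{Sp}_6$

Let $E$ be the $2\times2$ matrix unit $E_{12}$. The $\mathrm{SL}_2$-module $Y=\mathrm{Sym}^2\mathbb Q^2$ has basis $y_1=e_1^2$, $y_2=e_1e_2$, $y_3=e_2^2/2$. It has an invariant symmetric form with $\langle y_2,y_2\rangle=1$, $\langle y_1,y_3\rangle=-1$, and the other pairings zero.

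Write $(a,b)=e_2\otimes a+e_1\otimes b\in\mathbb Q^2\otimes Y$. The group $\mathrm{SL}_2\times\mathrm{SL}_2$ preserves the symplectic form
$$\omega((a,b),(a',b'))=\langle a,b'\rangle-\langle b,a'\rangle.$$
The vectors $z_1=(y_3,0)$ and $z_2=(y_1+y_2,y_3)$ span an isotropic plane. For $\gamma\in\mathrm{Sp}_6$ put
$$\Phi(\gamma)=\det\big(\omega(z_i,\gamma z_j)\big)_{i,j=1,2}.$$

**Lemma 4.1.** *For large $K$ there is $c>0$ such that $|\Phi(\gamma)|\ge c\|\Lambda^2\gamma\|$ for all $\gamma\in (F\times F)\setminus\{1\}$.*

*Proof.* The function $\Phi$ is a matrix coefficient of
$$\Lambda^2(\mathbb Q^2\otimes Y)\cong(\mathrm{Sym}^2\mathbb Q^2\otimes Y)\oplus\mathrm{Sym}^2Y.$$
For $\gamma=(g,h)$ this decomposition gives
$$\|\Lambda^2\gamma\|\le C(\|g\|^2\|h\|^2+\|h\|^4),\qquad \Phi(\gamma)=\Phi_1(g,h)+\Phi_2(h).$$
Here $\Phi_1$ is a polynomial of bidegree $(2,2)$ in the matrix entries, and $\Phi_2$ is homogeneous of degree 4. Direct calculation gives
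$$\Phi(1+sE,1+wE)=\det\begin{pmatrix}-sw^2/2&-w^2/2-s(w+1)\\ w^2/2+s(w-1)&2w+s\end{pmatrix}=\frac{w^4}4+\frac{s^2w^2}2-s^2 .$$
Hence $\Phi_1(E,E)=\frac12$, $\Phi_2(E)=\frac14$ and $\Phi_1(E,1)=-1$.

By Lemma 3.1, each nontrivial $g\in F$ equals $\pm\|g\|(E+O(\varepsilon))$, with $\|g\|\geq1/\varepsilon$. Consequently
$$\Phi(g,h)=\begin{cases}(\frac12+O(\varepsilon))\|g\|^2\|h\|^2+(\frac14+O(\varepsilon))\|h\|^4,& g\neq1,\ h\ne1,\\ (-1+O(\varepsilon))\|g\|^2,&g\neq1,\ h=1,\\ (\frac14+O(\varepsilon))\|h\|^4,&g=1,\ h\neq1.\end{cases}$$
The implied constants are absolute, so the lemma follows for small $\varepsilon$. ∎

### 4.2 Transfer to $\mathbf G$

The relative root system of $\mathbf G$ is irreducible of rank at least 3. By [BT, Théorème 7.2], $\mathbf G$ has a split semisimple $\mathbb Q$-subgroup that contains a maximal split torus and whose roots are the non-multipliable relative roots. We obtain a $\mathbb Q$-homomorphism $\mathbf H\to\mathbf G$ with finite kernel as follows.

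* In types $C_3$ and $BC_3$, take $\mathbf H=\mathrm{Sp}_6$.
* In types $C_k$ and $BC_k$ with $k\ge4$, take $\mathbf H=\mathrm{SL}_4$, with roots $e_i-e_j$ for $i,j\le4$.
* In all other types, take $\mathbf H=\mathrm{SL}_4$, corresponding to a closed subsystem $A_3$ of long roots. For $B_k$ and $F_4$ this is $\{\pm e_i\pm e_j:1\le i<j\le3\}$.

In $\mathrm{SL}_4$, let $t$ be the transvection of Section 3. In $\mathrm{Sp}_6$, let $t$ be the product of the symplectic transvections along $z_1$ and $z_2$. For $K$ sufficiently large and divisible, $F\times F$ maps into $G$. After replacing $t$ by a power, so does $t$.

Let $\eta$ be the cocharacter of an $\mathfrak{sl}_2$-triple for $\log t$. In a suitable rational basis it is $(1,0,0,-1)$ for $\mathrm{SL}_4$ and $(1,1,0)$ for $\mathrm{Sp}_6$. Its largest weight on $\mathfrak g=\mathrm{Lie}\,\mathbf G(\mathbb R)$ is 2. Let $\mathfrak g_2$ be that weight space and $m=\dim\mathfrak g_2$. Let $v$ span $\Lambda^m\mathfrak g_2$, and let $V\subset\Lambda^m\mathfrak g$ be the $\mathbf G$-submodule generated by $v$.

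The largest $\eta$-weight on $V$ is $2m$, with multiplicity one. By $\mathfrak{sl}_2$-theory,
$$(t-1)^{2m}=v\otimes f,\qquad (t-1)^{2m+1}=0,$$
where $f\neq0$ vanishes on all $\eta$-weight spaces except the lowest.

The lines through $v$ and $f$ are stable under the parabolic subgroup of $\mathbf H$ defined by $\eta$. So the nonzero function $\psi(\gamma)=f(\gamma v)$ on $\mathbf H$ is semi-invariant under this parabolic on both sides. Since the big Bruhat cell is dense, such a function is determined up to a scalar by its right character. That character is the weight of $v$, which is dominant. We write $\varpi_i$ for the fundamental weights.

*Case $\mathbf H=\mathrm{SL}_4$.* The weight of $v$ is $a\varpi_1+b\varpi_3$, with $a,b\geq0$ and $a+b=2m$. Hence $\psi(\gamma)$ is a nonzero multiple of $\varphi(\gamma)^a\varphi(\gamma^{-1})^b$. By (2),
$$|\psi(g\otimes h)|\ge c(\|g\|\|h\|)^{2m}\qquad\text{for }(g,h)\ne(1,1).$$

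The diagonal cocharacter of each $\mathrm{SL}_2$ factor is a sum of two orthogonal coroots of $A_3$. Its pairing with any relative root has absolute value at most 2. In types $C$ and $BC$ this is clear, since the cocharacter is a permutation of $(1,1,-1,-1,0,\dots,0)$. In the other types the pairing is an integer of absolute value at most $2\sqrt2$, by Cauchy–Schwarz.

It follows that $\|g\otimes h\|_{\mathfrak g}\le C\|g\|^2\|h\|^2$. Thus $\|g\otimes h\|_V\le C'(\|g\|\|h\|)^{2m}$, which proves (1).

*Case $\mathbf H=\mathrm{Sp}_6$.* The weight of $v$ is $m\varpi_2=m(e_1+e_2)$, so $\psi$ is a nonzero multiple of $\Phi^m$. The diagonal torus of $\mathbf H$ maps onto a maximal $\mathbb Q$-split torus of $\mathbf G$. The line through $v$ is stable under a minimal $\mathbb Q$-parabolic subgroup of $\mathbf G$.

Every weight of this torus on $V$ is therefore $m\varpi_2$ minus a sum of positive relative roots. The Cartan decomposition of $\mathrm{Sp}_6(\mathbb R)$ gives $\|\gamma\|_V\le C\|\Lambda^2\gamma\|^m$. Now (1) follows from Lemma 4.1.

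In both cases $\psi(1)=0$, so (1) also shows that $F\times F\to G$ is injective. Corollary 2.4 completes the proof of Theorem A. ∎

## 5. Undecidable membership in hyperbolic space

A *Lorentzian space* is a rational quadratic space $V$ of signature $(d,1)$. Let $\mathrm O^+(V)$ be the group of rational isometries preserving each sheet of the hyperboloid $\langle x,x\rangle=-1$. It acts on hyperbolic space $\mathbb H^d$. The stabiliser $\mathrm O^+(\Lambda)$ of a lattice $\Lambda\subset V$ is discrete.

**Theorem 5.1.** *There are a lattice $\Lambda$ in a Lorentzian space of dimension 10 and a finitely generated free subgroup $M\le\mathrm O^+(\Lambda)$ that is not a recursive set of matrices.*

### 5.1 A permutation with a non-recursive orbit

The next lemma combines Conway's encoding of counter machines [Co] with the Euler tour method for reversible computation [LMT].

**Lemma 5.2.** *There are a permutation $T$ of $\mathbb Z$ with a non-recursive orbit, and a finite partition of $\mathbb Z$ into progressions $m_i\mathbb Z+a_i$, such that*
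$$T(m_iy+a_i)=n_iy+a_i'\qquad(y\in\mathbb Z)$$
*for integers $a_i,a_i'$ and $m_i,n_i>0$.*

*Proof.* Take a two-counter machine for which halting from the configuration $(s_0,n,0)$ is undecidable [Mn]. We may assume that it empties both counters before entering its halting state $h$. Let $S$ be its set of states, and associate the primes 2 and 3 with the counters. Define a map $J$ on $S\times\mathbb Z$ as follows.

* If $s$ increments the counter with prime $p$ and passes to $s'$, put $J(s,x)=(s',5px)$.
* If $s$ tests that counter, put $J(s,x)=(s',5x/p)$ when $p\mid x$, and $J(s,x)=(s'',5x)$ otherwise. Here $s'$ follows a successful decrement and $s''$ follows a zero test.
* Put $J(h,x)=(h,5x)$.

Consider the graph joining each point to its image, and let $C$ be the component of $(h,1)$. Two points lie in the same component exactly when their forward orbits meet. So $(s_0,2^n)\in C$ exactly when the machine halts on $n$, and $C$ is not recursive. On $C$, define the *height* of $(s,x)$ to be the 5-adic valuation of $x$. The map $J$ increases height by one.

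Number the states from 0, and identify $S\times\mathbb Z$ with $\mathbb Z$ by $(s,x)\mapsto|S|x+s$. Then $J$ is affine with positive slope on each residue class modulo $m=6|S|$.

On $\mathbb Z\times\{0,\dots,m\}$, let $\iota$ interchange $(my+j,m)$ and $(J(my+j),j)$ for $y\in\mathbb Z$ and $0\le j<m$, and fix all other points. Let $\sigma$ add 1 to the second coordinate modulo $m+1$. Put $T=\sigma\circ\iota$.

We claim that for $x\in C$ and $j<m$, the forward $T$-orbit of $(x,j)$ contains $(x,j+1)$. This is clear if $\iota$ fixes $(x,j)$. Otherwise $T(x,j)=(x',0)$ with $J(x')=x$. By induction on height the orbit reaches $(x',m)$, whose image is $(x,j+1)$. This proves the claim.

Also, $T(x,m)$ has first coordinate $J(x)$. Hence the $T$-invariant set $C\times\{0,\dots,m\}$ is a single orbit. Identifying $(x,j)$ with $(m+1)x+j$ gives the required permutation. ∎

### 5.2 Doubling along a geodesic

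Let $V=W\oplus U$ be an orthogonal decomposition of a Lorentzian space, with $W$ of signature $(1,1)$. Let $\alpha$ be the geodesic defined by $W$. Let $\ell\in\mathrm O^+(V)$ act trivially on $U$ and translate $\alpha$ nontrivially. A group $\Gamma\le \mathrm O^+(V)$ containing $\ell$ is *collared along $\ell$* if
$$\operatorname{dist}(\alpha,\gamma\alpha)\ge2\qquad\text{for all }\gamma\in\Gamma\setminus\langle\ell\rangle.$$

**Lemma 5.3.** *Let $\Gamma$ be discrete, and let $\Delta\le\Gamma$ be separable and collared along $\ell$. Then $\Delta$ lies in a subgroup of finite index in $\Gamma$ that is collared along $\ell$.*

*Proof.* The group $\langle\ell\rangle$ acts cocompactly on $\alpha$. So the elements with $\operatorname{dist}(\alpha,\gamma\alpha)<2$ form finitely many double cosets of $\langle\ell\rangle$. Apart from $\langle\ell\rangle$ itself, these are disjoint from $\Delta$. Choose a subgroup of finite index that contains $\Delta$ and omits a representative of each. ∎

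**Lemma 5.4.** *Suppose that $\Gamma$ is collared along $\ell$ and preserves a lattice $\Lambda_W\oplus\Lambda_U$. Form the orthogonal sum $\widehat V=W\oplus U\oplus\bar U$, where $\bar U$ is a copy of $U$ on which $\Gamma$ acts trivially. Let $\gamma\mapsto\bar\gamma$ be conjugation by the interchange of $U$ and $\bar U$. Then $\langle\Gamma,\bar\Gamma\rangle$ preserves a lattice in $\widehat V$, and*
$$\langle\Gamma,\bar\Gamma\rangle=\Gamma*_{\langle\ell\rangle}\bar\Gamma.$$

*Proof.* Both groups preserve $\Lambda_W\oplus\Lambda_U\oplus\bar\Lambda_U$, and $\bar\ell=\ell$.

Let $x=(w,u,u')$ lie on the hyperboloid, with $|u|\le|u'|$. Put $\lambda=(1+|u'|^2)^{1/2}$. Then $y=(w,u)/\lambda$ lies on the hyperboloid of $V$, and
$$\sinh\operatorname{dist}(y,\alpha)=|u|/\lambda<1.$$
In particular $\operatorname{dist}(y,\alpha)<1$. For $\gamma\in\Gamma\setminus\langle\ell\rangle$, the collar condition gives $\operatorname{dist}(\gamma y,\alpha)>1$. The $U$-component of $\gamma x$ therefore has norm greater than $\lambda$, hence greater than $|u'|$.

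So $\Gamma\setminus\langle\ell\rangle$ maps $\{|u|\le|u'|\}$ into $\{|u|>|u'|\}$. The symmetric statement holds for $\bar\Gamma$. Every reduced word of positive length in the amalgam thus moves the points of $\alpha$ off $\alpha$. ∎

### 5.3 A three-dimensional lattice

We use the following facts about a non-uniform lattice in $\mathrm{Isom}(\mathbb H^3)$. The first three come from the work of Agol, Wise and others; see [AFW]. The last is due to Thurston [Th].

1. Finitely generated subgroups are separable.
2. Some subgroup of finite index is the fundamental group of a manifold that fibres over the circle. Fibre groups are finitely generated and free.
3. In a torsion-free such lattice, each convex cocompact subgroup is a retract of a subgroup of finite index.
4. For a fibred manifold, the nonzero rational multiples of classes of fibrations form an open subset of its first rational cohomology.

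Give $\mathbb Q^4$ the form $-2x_0^2+x_1^2+x_2^2+x_3^2$. It is isotropic, so $\mathrm O^+(\mathbb Z^4)$ is a non-uniform lattice. Let $W$ and $U$ be spanned by the first two and last two coordinate vectors. The element
$$b(x_0,x_1,x_2,x_3)=(3x_0+2x_1,\ 4x_0+3x_1,\ x_2,\ x_3)$$
translates the geodesic $\alpha$ of $W$.

The lattice contains a reflection. Conjugates of it have mirrors bounding arbitrarily small half-spaces near any point at infinity. Choose such a reflection $r$ whose half-space $P$ has distance at least 2 from $\alpha$ and has pairwise disjoint translates $b^jP$.

By ping-pong, every element of $\langle b,r\rangle\setminus\langle b\rangle$ maps $\alpha$ into some $b^jP$. Thus $\langle b,r\rangle$ is collared along $b$. By fact 1 and Lemma 5.3, it lies in a subgroup $A$ of finite index that is collared along $b$.

The axes of $b$ and $rbr$ have no common endpoint, so high powers of these elements generate a Schottky group. By facts 2 and 3, there is a torsion-free, orientation-preserving, fibred normal subgroup $A_0$ of finite index in $A$ in which powers of $b$ and $rbr$ are independent in rational homology. Here we use that both fibring and this independence pass to subgroups of finite index. Let $\beta$ generate $\langle b\rangle\cap A_0$.

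Call a pair $(p,q)$ of nonzero integers *admissible* if there is a homomorphism $\phi:A_0\to\mathbb Z$ with finitely generated free kernel such that
$$\phi(\beta)=p,\qquad\phi(r\beta r)=q.$$

**Lemma 5.5.** *Given finitely many positive rationals $\lambda_i$, there are integers $e,N\ge1$ such that, for each $i$, some sequence $N=p_0,p_1,\dots,p_e=N\lambda_i$ has all consecutive pairs admissible. The reversed sequences have the same property.*

*Proof.* Admissibility is preserved by multiplication by nonzero integers. It is also preserved by interchanging $p$ and $q$, as we may conjugate $\phi$ by $r$.

Let $R$ be the set of ratios $q/p$ of admissible pairs. By fact 4 and homological independence, $R$ contains all rationals in some open interval. Since $R=R^{-1}$, the set $R\cdot R$ contains all rationals near 1. So for one sufficiently large even $e$, each $\lambda_i$ is a product of $e$ elements of $R$. Take $N$ sufficiently divisible and multiply it by the partial products. ∎

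Lemma 5.4 gives a group
$$D=A*_{\langle b\rangle}\bar A$$
that preserves a lattice $\Lambda_1$ in a Lorentzian space of dimension 6. Put $\ell=r\bar r$.

### 5.4 Simulating the permutation

**Lemma 5.6.** *There is a right $D$-set $\Omega$ containing a copy $Z_0$ of $\mathbb Z$ with the following properties.*

*(a) Two points of $Z_0$ lie in the same $\langle\ell\rangle$-orbit exactly when they lie in the same $T$-orbit.*

*(b) The element $\beta$ preserves $Z_0$ and acts on it computably, with finitely many orbits.*

*(c) The stabiliser in $D$ of each point of $Z_0$ is finitely generated and free.*

*Proof.* **Pieces.** Let $\phi$ realise an admissible pair $(p,q)$. Form the induced $A$-set $X_\phi=\mathbb Z\times_{A_0}A$, in which
$$[y,g_0g]=[y+\phi(g_0),g]\qquad(g_0\in A_0).$$
It has finitely many $A$-orbits, and its point stabilisers are conjugates of $\ker\phi$. Call the points $[y,1]$ *inputs* and the points $[y,r]$ *outputs*. Then
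$$[y,1]\beta=[y+p,1],\qquad[y,r]\beta=[y+q,r],\qquad[y,1]r=[y,r].$$

No $\langle b\rangle$-orbit contains both an input and an output, because $r$ reverses orientation. Two inputs, or two outputs, can differ by $b^j$ only if $b^j\in\langle\beta\rangle$. So the $\langle b\rangle$-set generated by the inputs is induced from the $\langle\beta\rangle$-set of inputs, and it consists of finitely many free orbits. The same holds for the outputs. There are identical pieces for $\bar A$.

**Levels.** Apply Lemma 5.5 to the numbers $1/m_i$ and $1/n_i$ from Lemma 5.2. Take copies $Z_0,\dots,Z_{2e}$ of $\mathbb Z$, and let $\beta$ act on them as follows.

* On levels $0,\dots,e$, use the partition into progressions $\{n_iy+a_i'\}$. On the $i$th progression, $\beta$ shifts $y$ by the successive terms of a sequence from $N$ to $N/n_i$.
* On levels $e,\dots,2e$, use the partition into progressions $\{m_iy+a_i\}$. On the $i$th progression, $\beta$ shifts $y$ by the successive terms of a sequence from $N/m_i$ to $N$.

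On level $e$ both rules give $x\mapsto x+N$. The map $T:Z_{2e}\to Z_0$ commutes with $\beta$, and we use it to identify these two levels.

For each $0\le j<2e$ and each progression used between levels $j$ and $j+1$, take a piece for the corresponding admissible pair. Use an $A$-piece if $j$ is even and an $\bar A$-piece if $j$ is odd. Using the parameter $y$, identify its inputs with that progression in $Z_j$ and its outputs with that progression in $Z_{j+1}$. Extend these identifications $\langle b\rangle$-equivariantly.

We obtain an $A$-set and an $\bar A$-set, each with finitely many orbits, glued along finitely many free $\langle b\rangle$-orbits.

**Completion.** Some $\langle b\rangle$-orbits $O$ still lack an action of one of the two factors. Attach $O\times_{\langle b\rangle}A$ or $O\times_{\langle b\rangle}\bar A$ along each such $O$, as appropriate, and repeat indefinitely. The union $\Omega$ carries actions of $A$ and $\bar A$ that agree on $b$. So it is a $D$-set.

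The element $\ell$ sends $x\in Z_{2j}$ to $x\in Z_{2j+2}$. The first return to $Z_0$ is thus $\ell^e$, and it acts as $T$. This proves (a). Part (b) holds by construction.

By Bass–Serre theory, a point stabiliser is the fundamental group of the following graph of groups. Its vertices are the $A$-orbits and $\bar A$-orbits within the $D$-orbit of the point. Its edges are the $\langle b\rangle$-orbits. Its groups are the corresponding point stabilisers.

The completion adds only trees in which each new vertex group equals the group of its attaching edge. These do not change the fundamental group. What remains is a finite graph with trivial edge groups and finitely generated free vertex groups. This proves (c). ∎

### 5.5 Proof of Theorem 5.1

We first check that we can double along $\ell$. Let $\nu=(w,u,0)$ be a unit normal to the mirror of $r$. For $x\in\alpha$, the number $|\langle x,w\rangle|$ is the hyperbolic sine of the distance from $x$ to the mirror. It is always at least $\sinh2$, which forces $\langle w,w\rangle\le-\sinh^22$.

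The normal $\bar\nu=(w,0,u)$ to the mirror of $\bar r$ therefore satisfies $\langle\nu,\bar\nu\rangle<-1$. So the two normals span a rational plane $W_1$ of signature $(1,1)$. The element $\ell$ translates its geodesic and acts trivially on $U_1=W_1^\perp$.

The subgroup
$$\{\gamma\in D:\gamma|_{U_1}=1,\ \det\gamma=1\}$$
is a discrete group of translations of this geodesic, hence cyclic. It equals $\langle\ell\rangle$, because $\ell$ has cyclically reduced length two in the amalgam and so is not a proper power. Failure of the displayed equations persists modulo a large prime. Hence $\langle\ell\rangle$ is separable in $D$.

The stabiliser of $(\Lambda_1\cap W_1)\oplus(\Lambda_1\cap U_1)$ has finite index in $D$ and contains $\ell$. With Lemma 5.3, we obtain a subgroup $D'$ of finite index that preserves this lattice and is collared along $\ell$. By Lemma 5.4, the double
$$D'*_{\langle\ell\rangle}\widetilde{D'}$$
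lies in $\mathrm O^+(\Lambda)$ for a lattice $\Lambda$ of dimension $2+4+4=10$. A tilde denotes the second copy.

Choose $x_0\in Z_0$ with non-recursive $T$-orbit, and let $\Sigma$ be its stabiliser in $D'$. By Lemma 5.6, $\Sigma$ is finitely generated and free. The orbit is infinite, so $\Sigma\cap\langle\ell\rangle=1$. By the normal form theorem,
$$M=\langle\Sigma,\widetilde\Sigma\rangle=\Sigma*\widetilde\Sigma$$
is finitely generated and free. For $g\in D'$ we claim that
$$g\tilde g^{-1}\in M\iff g\in\Sigma\langle\ell\rangle\iff x_0g\in x_0\langle\ell\rangle.\tag{3}$$

The second equivalence is immediate. If $g=\sigma\ell^j$ with $\sigma\in\Sigma$, then $g\tilde g^{-1}=\sigma\tilde\sigma^{-1}\in M$. Conversely, suppose $g\tilde g^{-1}\in M$ and $g\notin\langle\ell\rangle$. This element has reduced length two, so it equals $\sigma_1\tilde\sigma_2$ with $\sigma_1,\sigma_2\in\Sigma$. Comparing normal forms gives $g\in\sigma_1\langle\ell\rangle$.

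Choose a positive power $\beta'$ of $\beta$ lying in $D'$. It has finitely many orbits on $Z_0$. For each of these orbits that lies in $x_0D'$, fix $g_i\in D'$ with $x_0g_i$ in that orbit. This is a finite amount of data.

Given $x\in Z_0$, we can determine its $\beta'$-orbit. If that orbit is not contained in $x_0D'$, then $x\notin x_0\langle\ell\rangle$. Otherwise we can compute $g=g_i(\beta')^j$ with $x=x_0g$. If $M$ were recursive, (3) would now decide whether $x$ lies in the $T$-orbit of $x_0$. That orbit is not recursive, so neither is $M$. ∎

## 6. Proofs of Theorems B and C

Let $V_0$, $\Lambda$ and $M$ be the space, lattice and subgroup of Theorem 5.1.

Suppose $q$ has signature $(n,1)$ with $n\ge12$. By Meyer's theorem, a nondegenerate indefinite rational form in at least four variables represents every nonzero rational. Diagonalise $V_0$, and represent its ten coefficients successively in orthogonal complements, leaving the negative one until last. This embeds $V_0$ isometrically as a proper subspace of $(\mathbb Q^{n+1},q)$. For $\mathbf G=\mathrm{SL}_n$ with $n\geq11$, write $\mathbb Q^n=V_0\oplus\mathbb Q^{n-10}$.

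In either case, extend isometries of $V_0$ by the identity on the complement. Some torsion-free subgroup $\Gamma$ of finite index in $\mathrm O^+(\Lambda)$ then lies in the given arithmetic subgroup. The group $\Gamma$ is finitely generated and is a recursive set of matrices.

The group $M_0=M\cap\Gamma$ is finitely generated and free. It is not recursive, because $M$ is a finite union of its cosets. So membership in $M_0$ is undecidable in $\Gamma$. This proves Theorem B.

Next we show that $\Gamma$ is well placed, using the standard representation.

*Orthogonal case.* The rational isotropic vectors span $\mathbb Q^{n+1}$, so we can choose one, $v$, outside $V_0$. Its projection $o$ to $V_0$ satisfies $\langle o,o\rangle<0$. Choose a rational $w\perp v$ with $\langle w,w\rangle\neq0$. The unipotent isometry
$$t(x)=x+\langle x,v\rangle w-\langle x,w\rangle v-\tfrac12\langle w,w\rangle\langle x,v\rangle v$$
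satisfies $(t-1)^3=0$ and $(t-1)^2=v\otimes f$, where $f=-\langle w,w\rangle\langle v,\cdot\rangle$.

*Special linear case.* Choose $o\in V_0$ with $\langle o,o\rangle<0$, and a basis vector $e$ of the complement with coordinate function $e^*$. Extend $\langle o,\cdot\rangle$ by zero on the complement, and put
$$v=o+e,\qquad f=\langle o,\cdot\rangle-\langle o,o\rangle e^*,\qquad t=1+v\otimes f.$$

In both cases a power of $t$ lies in $G$, and passing to that power only rescales $f$. Moreover $f(\gamma v)$ is a fixed nonzero multiple of
$$\langle o,\gamma o\rangle-\langle o,o\rangle=\langle o,o\rangle(\cosh d_\gamma-1),$$
where $d_\gamma$ is the distance by which $\gamma$ moves the point of $\mathbb H^9$ defined by $o$.

Since $\Gamma$ is discrete and torsion-free, $d_\gamma$ is bounded away from zero for $\gamma\ne1$. Also $\|\gamma\|_V\le C\cosh d_\gamma$. So (1) holds.

Apply Corollary 2.3 using a free basis of $M_0$. By Proposition 2.2(b), every $H_j\neq G$ is freely generated by the given tuple. Finally, Zariski density is decidable [DJK], so we may delete the terms that are not Zariski dense. No term equal to $G$ is deleted, and what remains is still a test sequence. This proves Theorem C. ∎
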